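# Logarithmic Transport in the Anderson Model Coupled to Reservoirs at Zero Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a quantum particle on $\mathbb Z^d$ in a random potential, weakly coupled to gapless Bose fields, one at each site, which start in their vacuum. We prove that the distance travelled by time $t$ lies between $(\log t)^{1-o(1)}$ and a fixed power of $\log t$, and that the Hamiltonian has no eigenvalues. This holds in every dimension, for every strength of the disorder, and without restriction on the energy. The coupling thus excludes diffusion as well as localization.

## I. Introduction

We study the long-time motion of a particle in a disordered crystal to which it can give up energy.

For the isolated particle, the Anderson model [1], the motion depends on the dimension and on the disorder. The particle is localized in one dimension [17], and in any dimension at large disorder or low energy [14, 2]. At weak disorder in dimension $d\ge3$ it is expected to diffuse. Diffusion was derived in a scaling limit in [11]. A recent preprint [21] reports absolutely continuous spectrum at fixed weak disorder, and a proof of diffusion for $d=3$ based on it is proposed in [15].

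Much less is known when the particle interacts with a quantized field. At positive temperature and without disorder, diffusion was proven in [7] for independent reservoirs at the lattice sites, and in [8] for a common phonon field. Fröhlich and Schenker [13] showed that Markovian thermal noise makes a disordered system diffusive. The closest rigorous work on a disordered Hamiltonian model is that of Mavi and Schenker [19]. They prove localization bounds for the Holstein model at small hopping and bounded energy. Their phonons have a single frequency and cannot carry energy away. For the effect of phonon dispersion there are numerical results [5].

At zero temperature, the theory of energy-loss hopping [20, 22] predicts that a particle descends through ever deeper and rarer localized states, and covers a distance of order $\log t$. That theory presupposes localized eigenstates and a rate equation. To our knowledge, it has not been shown that a Hamiltonian dynamics with continuous boson spectrum behaves in this way at fixed coupling.

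For the reservoirs of [7], taken at zero temperature and with a small fixed coupling, we prove the following main results:

- The particle stays within a distance $(\log t)^\kappa$ of its starting point. No localization of the isolated particle is assumed.
- It leaves the ball of radius $(\log t)^{1-\delta}$, for every $\delta>0$, and the Hamiltonian has no eigenvalues.

We use complex dilation, Wick ordering and the pull-through formula [4, 12], a splitting of Fock space as in [9], and the multiscale analysis of [14, 10]. The difficulty is that the number of emitted bosons is not controlled, while their energy is. We therefore estimate the state multiplied by $e^{-\beta H_f}$. This weight turns the hard bosons into an absorbing medium and leaves the soft ones as a small perturbation.

## II. Definition of the Model

We write $|x|$ for the maximum norm on $\mathbb Z^d$, and $\Lambda_L=\{x:|x|\le L\}$. A *cube* of radius $L$ is a translate of $\Lambda_L$, and a *box* is a product of finite intervals.

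The particle has Hilbert space $\ell^2(\mathbb Z^d)$ and position operator $X$. The projection onto $\delta_x$ is $n_x$. Its Hamiltonian is
$$h=-\Delta+V,\qquad 0\le-\Delta\le4d .$$
The $V_x$ are independent, with a common density $\rho$ that is supported in $[0,\lambda]$ and bounded there from above and below by positive constants.

The reservoirs are described by the symmetric Fock space $\mathcal F$ over $\mathfrak h=\ell^2(\mathbb Z^d)\otimes L^2(\mathbb R_+,d\omega)$. Its vacuum is $\Omega$, the vacuum projection is $P$, and $H_f=d\Gamma(\omega)$. We set $a_x(f)=\int f(\omega)a_x(\omega)\,d\omega$, which is *linear* in $f$. For $f\in\mathfrak h$ we set $a(f)=\sum_xa_x(f_x)$, and similarly for $a^*$.

The Hamiltonian on $\ell^2(\mathbb Z^d)\otimes\mathcal F$ is
$$H=h+H_f+gW(v),\qquad W(f)=\sum_xn_x\big(a_x^*(f)+a_x(f)\big),\tag{II.1}$$
with the superohmic form factor
$$v(\omega)=\omega^{\nu/2}e^{-\omega/\omega_c},\qquad \nu>1,\quad\omega_c>0 .$$
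It is selfadjoint on $D(H_f)$. We study
$$\psi_t=e^{-itH}\psi_0,\qquad\psi_0=\delta_0\otimes\Omega .$$

For a box $B$, we denote by $h_B$ and $H_B$ the compressions to $\ell^2(B)$ and $\ell^2(B)\otimes\mathcal F$, and we put $\mathcal E(B)=\inf\operatorname{spec}H_B$. Constants $c,C>0$ depend only on $d,\rho,\nu,\omega_c$, unless stated otherwise. We always take $|g|$ small. In particular $H_B\ge-1$.

### A. Background

We use the following known facts.

**(F1)** *Path integral* (see, e.g., [18]). For $\tau>0$,
$$n_xe^{-\tau H_B}n_y=\int\mu_{xy}(dY)\;e^{-a^*(F_Y^+)}\,e^{-\tau H_f}\,e^{-a(F_Y^-)} .\tag{II.2}$$
Here $Y$ is a nearest-neighbor path in $B$ from $y$ to $x$,
$$F_Y^-=g\int_0^\tau\delta_{Y_s}\otimes e^{-s\omega}v\,ds ,$$
and $F_Y^+$ is the same expression for the reversed path. The measure $\mu_{xy}$ is the positive path measure of $e^{-\tau h_B}(x,y)$, multiplied by
$$\exp\Big(g^2\iint_{s'<s}\mathbf 1(Y_s=Y_{s'})\int v^2e^{-(s-s')\omega}\,d\omega\,ds'\,ds\Big).$$
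Its mass is $Z^B_\tau(x,y)=\langle\delta_x\otimes\Omega,e^{-\tau H_B}\delta_y\otimes\Omega\rangle$. The integrand in the exponent is nonnegative. Hence $Z^B$ increases with $B$, and
$$Z^B_{\tau+\tau'}(x,y)\ge Z^B_\tau(x,y')Z^B_{\tau'}(y',y),\qquad Z^B_1(x,y)\ge c\ \text{ for neighbors }x,y.\tag{II.3}$$

**(F2)** *Ground states* [16, 18]. Since $v/\omega\in L^2$, the operator $H_B$ has a normalized ground state $\varphi$. It is unique by the Perron–Frobenius theorem, and its mean boson number is at most $g^2\|v/\omega\|^2\le\frac12$.

Write $P\varphi=w\otimes\Omega$. Then $\|w\|^2\ge\frac12$. Since $w_x\bar w_y=\lim_{\tau\to\infty} e^{\tau\mathcal E(B)}Z_\tau^B(x,y)$, we may take $w\ge0$, and (II.3) gives
$$w_y\ge c\,w_x\quad\text{for neighbors }x,y.\tag{II.4}$$
If $x\in B$ and $B'\subset B\cap(x+\Lambda_\ell)$ is a box, then
$$Z^B_{2\tau}(x,x)\ge e^{-C\ell-2\tau\mathcal E(B')}\qquad(\ell\ge1,\ \tau\ge d\ell).\tag{II.5}$$
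To see this, use (II.3) to walk from $x$ to the site where the function $w$ of $B'$ is largest, stay there, and return.

**(F3)** *Spectral averaging* [6]. If $T$ is selfadjoint, $n$ is an orthogonal projection, $\xi=n\xi$ and $\operatorname{Im}z>0$, then
$$\int\operatorname{Im}\langle\xi,(T+sn-z)^{-1}\xi\rangle\,ds\le\pi\|\xi\|^2 .$$

**(F4)** *The isolated particle* [3, 17, 23]. The probability that $\inf\operatorname{spec}h_{\Lambda_L}\le2L^{-1/2}$ decays faster than any power of $L$. The probability that $\operatorname{dist}(E,\operatorname{spec}h_B)\le\eta$ is at most $C|B|\eta$. For $d=1$, the normalized eigenvectors $\phi_j$ of $h_B$ satisfy
$$\mathbb E\sum_j|\phi_j(x)\phi_j(y)|\le Ce^{-c|x-y|},$$
uniformly in $B$.

## III. Statement of the Main Results

**Theorem III.1.** *Let $d\ge1$, and let $\rho,\nu,\omega_c$ be as above, with $\lambda>0$ arbitrary. There are $g_0>0$ and $\kappa=\kappa(d)<\infty$ such that the following statements hold for $0<|g|\le g_0$.*

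*($\mathscr T1$) For every $p>0$,*
$$\mathbb E\Big[\sup_{t\ge2}\ (\log t)^{-\kappa p}\,\langle\psi_t,|X|^p\psi_t\rangle\Big]<\infty .$$

*($\mathscr T2$) For every $\delta>0$,*
$$\lim_{T\to\infty}\mathbb E\,\frac1T\int_0^T\big\|\mathbf 1\big(|X|\le(\log T)^{1-\delta}\big)\psi_t\big\|^2\,dt=0 .$$

*($\mathscr T3$) Almost surely, $H$ has no eigenvalues.*

The three statements are proven in Sections IV, V and VI. Three technical proofs are deferred to the Appendix.

### A. Remark about the scope of the results

Statement ($\mathscr T1$) covers the parameters for which the isolated particle is expected to diffuse. Statements ($\mathscr T2$) and ($\mathscr T3$) cover those for which it is completely localized. The threshold $g_0$ depends on the disorder.

The lower bound reaches the exponent predicted in [20, 22], up to an arbitrarily small loss. The upper bound does not: we obtain $\kappa=48(d+1)(6d+13)+3$. We do not treat strong coupling, or a single field shared by all sites.

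## IV. Proof of ($\mathscr T1$) in the main Theorem

### A. Dilated Hamiltonians

Let $\mathcal K$ be a Hilbert space. Let $A$ be a selfadjoint operator on it that is bounded below, and let $n_x$ be mutually orthogonal projections with sum $\mathbf 1$. Put
$$v_\beta=v\sqrt{1-e^{-2\beta\omega}}\quad(1\le\beta\le\infty),\qquad\zeta=e^{-i\pi/4},\qquad f_\zeta(\omega)=\zeta^{1/2}f(\zeta\omega).$$
On $\mathcal K\otimes\mathcal F$ we define
$$K=A+H_f+gW(v_\beta),\qquad\widehat K=A+\zeta H_f+gW\big((v_\beta)_\zeta\big).$$
We regard $G(z)=P(K-z)^{-1}P$ as an operator on $\mathcal K$.

Call $f\in\mathfrak h$ *admissible* if it has finitely many nonzero components, each analytic for $\operatorname{Re}\omega>0$ and $O(e^{-b|\omega|})$, for some $b>0$, on $|\arg\omega|\le\pi/4$.

**Lemma IV.1.** *Uniformly in $\mathcal K$, $A$ and $\beta$, one has $\|e^{-it\widehat K}\|\le2$ for $t\ge0$. For $\operatorname{Im}z>0$,*
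$$\|(\widehat K-z)^{-1}\|\le\frac2{\operatorname{Im}z},\qquad\big\|(\widehat K-z)^{-1}-G(z-\zeta H_f)\big\|\le\frac{C|g|}{\operatorname{Im}z}.\tag{IV.1}$$
*For admissible $f,f'$,*
$$Pe^{a(f)}(K-z)^{-1}e^{a^*(f')}P=Pe^{a(f_\zeta)}(\widehat K-z)^{-1}e^{a^*(f'_\zeta)}P.\tag{IV.2}$$

The proof is in Appendix A.1.

For $\xi=P\xi$ and $\Psi=(\widehat K-z)^{-1}\xi$, the pull-through formula reads
$$a_x(\omega)\Psi=-g\,(v_\beta)_\zeta(\omega)\,(\widehat K+\zeta\omega-z)^{-1}n_x\Psi .\tag{IV.3}$$
It also holds for $K$, with $\zeta$ replaced by $1$.

For $A=h_B$ we write $H_B^\beta$ and $\widehat H_B^\beta$ in place of $K$ and $\widehat K$, so that $H_B^\infty=H_B$. We set
$$r_B(E,\eta)=\eta\,\big\|(H_B^\beta-E-i\eta)^{-1}P\big\|,\qquad E_+=4d+\lambda+1 .$$

**Lemma IV.2.** *Let $0<\eta\le1/50$ and $E\in\mathbb R$.*

*(a) If $r_B(E,\eta)\le1/12$, then $\|(\widehat H_B^\beta-E)^{-1}\|\le1/\eta$.*

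*(b) $\mathbb P\big(r_B(E,\eta)>1/24\big)\le C|B|\eta$.*

*(c) If $|E-E'|\le\eta$, then $r_B(E',\eta)\le2r_B(E,\eta)$.*

*(d) At most $C|B|$ points $E\in\eta\mathbb Z$ satisfy $r_B(E,\eta)>1/24$.*

*(e) If $E\notin[-1,E_+]$, then $r_B(E,\eta)\le1/24$.*

*Proof.* Put $z=E+i\eta$. For real $\mu$ and $s\ge0$ we have $|\mu-z|\le3|\mu-z+\zeta s|$. Under the hypothesis of (a), this gives $\|G(z-\zeta H_f)\|\le1/(4\eta)$. By (IV.1), $\|(\widehat H_B^\beta-z)^{-1}\|\le1/(2\eta)$, and (a) follows by a Neumann series.

The Hilbert–Schmidt norm bounds the operator norm, so
$$r_B(E,\eta)^2\le\sum_{x\in B}\eta\operatorname{Im}\langle\delta_x\otimes\Omega,(H_B^\beta-z)^{-1}\delta_x\otimes\Omega\rangle .$$
By (F3), the right side has expectation at most $C|B|\eta$. Its sum over $E\in\eta\mathbb Z$ is at most $4|B|$. This proves (b) and (d).

Statement (c) follows from the spectral theorem. In case (e), $E$ has distance at least $1$ from $\operatorname{spec}h_B$. The second resolvent identity then gives $r_B\le\eta+|g|\|v\|$. ∎

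The next lemma says that a state cannot sustain transitions to lower energy for long, because each of them deposits energy in the field.

**Lemma IV.3.** *Let $|E|\le E'$ and $0<\eta\le\gamma\le1$. Let $\xi=P\xi$ be a unit vector, and $\psi=(H_B^\beta-E-i\eta)^{-1}\xi$. Then*
$$\sum_x\big\|\mathbf 1(H_B^\beta\le E-\gamma)\,n_x\psi\big\|^2\le C_{E'}\,\frac{\eta}{g^2\gamma^{\nu+2}}\,\|\psi\|^2 .$$

*Proof.* From $1=\langle(H_B^\beta-E+i\eta)\xi,\psi\rangle$ we get $1\le C_{E'}\|\psi\|$. Since $H_f\le2H_B^\beta+C$, it follows that $\langle\psi,H_f\psi\rangle\le C_{E'}\|\psi\|^2$. On the other hand, by (IV.3),
$$\langle\psi,H_f\psi\rangle=g^2\sum_x\int\omega\,v_\beta^2\,\big\|(H_B^\beta+\omega-E-i\eta)^{-1}n_x\psi\big\|^2d\omega .$$
For a spectral point $\mu\in[-1,E-\gamma]$, keep only $\omega\in[E-\mu,E-\mu+\eta]$. There $\omega v_\beta^2\ge c_{E'}\gamma^{\nu+2}$, and the squared resolvent has integral $\pi/(4\eta)$. ∎

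### B. Decay of the dilated Green function

Given a cube $\Lambda$ of radius at least $L$ and $x\in\Lambda$, put $B_L(x)=\Lambda\cap(x+\Lambda_L)$ and
$$\Theta_L(x,E)=\big\|n_x(\widehat H^\beta_{B_L(x)}-E)^{-1}\mathbf 1(|X-x|=L)\big\| .$$
We set $\Theta_L=\infty$ if the inverse does not exist.

**Proposition IV.4.** *For small $g\ne0$ there is $L_1(g)$ such that, for all $L\ge L_1(g)$ and all $\Lambda$, $x$, $\beta$ and $E\in\mathbb R$,*
$$\mathbb P\big(\Theta_L(x,E)>e^{-L^{1/12}}\big)\le e^{-L^{1/12}} .$$

*Proof.* Fix $E$ and $\beta$. We say that $\mathrm P(L,\theta)$ holds if $\mathbb P(\Theta_L(x,E)>\theta)\le\theta$ for all $\Lambda$ and $x$.

We shall use the Combes–Thomas bound. For $\eta\le1$,
$$\big\|(\widehat H^\beta_{B_L(x)}-E)^{-1}\big\|\le1/\eta\quad\Longrightarrow\quad\Theta_L(x,E)\le(2/\eta)\,e^{-c\eta L}.\tag{IV.4}$$
It holds because conjugation by $e^{c\eta|X-x|}$ changes the operator by at most $\eta/2$.

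**Step (1).** *We prove $\mathrm P(L_0,L_0^{-10d})$ for a large $L_0$.*

In the first three cases below, $L_0$ is a large constant, chosen before $g$. We write $B=B_{L_0}(x)$.

*(i) $E\notin[-1,E_+]$.* Use Lemma IV.2(a), (e) with $\eta=1/50$, and then (IV.4).

*(ii) $d=1$ and $E\in[-1,E_+]$.* By (F4), outside an event of probability $CL_0^{-11}$, we have $\operatorname{dist}(E,\operatorname{spec}h_B)\ge L_0^{-12}$ and $\sum_j|\phi_j(x)\phi_j(y)|\le e^{-cL_0}$ for $|y-x|=L_0$.

Since $|\mu+\zeta s|\ge|\mu|/\sqrt2$ for real $\mu,s$, the resolvent at $g=0$ has norm at most $2L_0^{12}$, and $\Theta_{L_0}\le CL_0^{12}e^{-cL_0}$. The interaction is relatively bounded, uniformly in $\beta$. A Neumann series therefore gives the claim for small $g$.

*(iii) $d\ge2$ and $-1\le E\le E_1$,* where $E_1:=L_0^{-1/2}$. By (F4), $h_B\ge2E_1$ outside an event of probability $L_0^{-10d}$. Then
$$\operatorname{Re}(\widehat H_B^\beta-E)\ge E_1-Cg^2\ge E_1/2,$$
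and (IV.4) applies.

*(iv) $d\ge2$ and $E_1\le E\le E_+$.* Keep $E_1$ from (iii), but now take $L_0=\lceil|g|^{-5}\rceil$ and $\eta=g^4$. For $y\in B$, put $m_y=\|\mathbf 1(h_B\le E_1/4)\delta_y\|^2$. We claim that
$$\min_{y\in B}m_y\ge|g|\quad\Longrightarrow\quad r_B(E,\eta)\le1/12 .\tag{IV.5}$$

Suppose that $r_B(E,\eta)>1/12$. Then some $\psi$ as in Lemma IV.3 has $\eta\|\psi\|>1/12$. Hence
$$\|P\psi\|\ge\operatorname{Im}\langle\xi,\psi\rangle=\eta\|\psi\|^2\ge\|\psi\|/12 .$$
Choose $f\in C_0^\infty((-1,E_1/2))$ with $0\le f\le1$ and $f=1$ on $[0,E_1/4]$. By the Helffer–Sjöstrand formula, $\|f(H_B^\beta)-f(h_B+H_f)\|\le C|g|$, uniformly in $B$ and $\beta$. Lemma IV.3 with $\gamma=E_1/2$ then gives
$$\min_ym_y\,\|P\psi\|^2\le\sum_y\|f(h_B+H_f)n_y\psi\|^2\le C(\eta g^{-2}+g^2)\|\psi\|^2 .$$
So $\min_ym_y\le Cg^2<|g|$, which proves (IV.5).

Call a cube of radius $b$ a *well* if $V\le E_1/16$ on it. Here $b$ is a constant so large that $h$, restricted to a well, has an eigenvalue below $E_1/8$. If $B\cap(y+\Lambda_n)$ contains a well, then (II.5) at $g=0$ yields
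$$e^{-Cn-\tau E_1/4}\le e^{-2\tau h_B}(y,y)\le m_y+e^{-\tau E_1/2}\qquad(\tau\ge dn).$$
Taking for $\tau$ a large multiple of $n$, we find $m_y\ge e^{-C'n}$.

Now let $n=\lfloor\log(1/|g|)/C'\rfloor$. The probability that some $y\in B$ has no such well is at most $CL_0^de^{-cn^d}$. Since $d\ge2$, this is smaller than any power of $|g|$. The claim follows from (IV.5), Lemma IV.2(a) and (IV.4).

**Step (2).** *If $L$ is large, $\theta\le L^{-10d}$ and $\mathrm P(L,\theta)$ holds, then $\mathrm P(L',\theta^{3/2})$ holds for $100L\le L'\le10^4L$.*

Let $B=B_{L'}(x)$, and call $y\in B$ *bad* if $\Theta_L(y,E)>\theta$. We use Lemma IV.2 with $\eta=\theta^2$, and the independence of disjoint boxes. Outside an event of probability $CL^{2d}\theta^2\le\theta^{3/2}$:

- the resolvents in $B$ and in all $B_{6L}(y)$, $y\in B$, have norm at most $\theta^{-2}$;
- any two bad points are within distance $2L$.

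Let $\xi$ be a unit vector supported where $|X-x|=L'$, and put $m(y)=\|n_y(\widehat H_B^\beta-E)^{-1}\xi\|\le\theta^{-2}$. Assume $|y-x|+10L<L'$. If $y$ is not bad, the geometric resolvent identity gives
$$m(y)\le CL^d\theta\max_{|y'-y|=L+1}m(y').$$
If $y$ is bad, we use the same identity for $B_{6L}(y)$, at the cost of a factor $CL^d\theta^{-2}$. After that, the next three steps start at points which are not bad. Since $(CL^d)^4\theta\le\theta^{1/2}$, both cases give
$$m(y)\le\theta^{1/2}\max_{|y'-y|\le10L}m(y').$$
Eight iterations yield $m(x)\le\theta^2$, which proves Step (2).

The condition $\theta\le L^{-10d}$ is reproduced on passing from $L$ to $100L$. Hence $\mathrm P\big(L,\exp(-(3/2)^k)\big)$ holds for $100^kL_0\le L\le100^{k+1}L_0$ and $k\ge1$. Since $100^{1/12}<3/2$, the proposition follows. ∎

### C. Splitting of the field

For $\beta<\infty$, consider the isometry
$$J:\mathfrak h\to\mathfrak h\oplus\mathfrak h,\qquad Jf=\big(\sqrt{1-e^{-2\beta\omega}}\,f,\ e^{-\beta\omega}f\big).$$
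Its second quantization $\Gamma(J)$ maps $\mathcal F$ isometrically into $\mathcal F_1\otimes\mathcal F_2$. We call the first field *hard* and the second *soft*. Let $H_2$ be the energy of the soft field, and let $W_2$ be its interaction, with form factor $g\,ve^{-\beta\omega}$.

Fix a box $\Lambda\ni0$. We apply Subsection A to the hard field, with
$$\mathcal K=\ell^2(\Lambda)\otimes\mathcal F_2,\qquad A=h_\Lambda+H_2+W_2 .$$
Thus $\widehat K=\widehat H_\Lambda^\beta+H_2+W_2$, and $P$ projects onto the hard vacuum.

We have $\Gamma(J)H_\Lambda=K\Gamma(J)$. Identifying $\mathcal F_2$ with $\mathcal F$, we also have $P\Gamma(J)=e^{-\beta H_f}$. Hence (IV.2) gives the exact identity
$$e^{-\beta H_f}(H_\Lambda-z)^{-1}\psi_0=P\Psi,\qquad\Psi:=(\widehat K-z)^{-1}\psi_0 .\tag{IV.6}$$

### D. Confinement of the particle

From now on $g$ is fixed. For a large integer $L$, we put
$$\varepsilon=e^{-L},\quad\ell=L^{24},\quad M=\ell^{2d+2},\quad\eta=M^{-d-2},\quad\sigma=\eta^2,\quad\beta=\eta^{-6}.$$
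We also put $D=\beta ML^3=L^\kappa$, $\Lambda=\Lambda_D$ and $E_-=16d+14$.

**Proposition IV.5.** *For large $L$ there is an event $\mathcal G_L$, of probability at least $1-e^{-L^2/2}$, on which*
$$\|\psi_t-e^{-itH_\Lambda}\psi_0\|\le e^{-cL^2}\qquad(0\le t\le e^L).$$

*Proof.* The proof consists of four steps.

**Step (1).** *Resonances are sparse in position and energy.*

On pairs $(x,k)\in\Lambda\times\sigma\mathbb Z$ we use the distance $\max(|x-x'|,|k-k'|/\eta)$. A pair is *resonant* if $r_{B_\ell(x)}(k,\eta)>1/12$. It is *singular* if $k\in\eta\mathbb Z$ and $r_{B_\ell(x)}(k,\eta)>1/24$. By Lemma IV.2(c), every resonant pair is within distance $1$ of a singular one.

Let $\mathcal G_L$ be the event on which the following two conditions hold.

- $\Theta_\ell(x,k)\le e^{-L^2}$ for all pairs with $-E_--1\le k\le L^2$.
- No ball of radius $3M$ around a singular pair contains $L^2$ singular pairs whose boxes $B_\ell(x)$ are disjoint.

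By Lemma IV.2(b), a given ball violates the second condition with probability at most
$$\big((6M+1)^{d+1}C\ell^d\eta\big)^{L^2}\le e^{-L^2}.$$
By Lemma IV.2(e), the number of possible centers is polynomial in $L$. Together with Proposition IV.4, this gives the stated probability.

We work on $\mathcal G_L$. By Lemma IV.2(d), every ball of radius $M+1$ contains at most $CL^2\ell^{2d}$ singular pairs. Put $b=3L(\ell+1)$. Since $M/b\gg L^2\ell^{2d}$, the pigeonhole principle shows:

> $(*)$ For every pair $(x_0,k_0)$ there is an integer $s\in[b,M-b]$ such that no resonant pair has distance in $[s-b,s+b]$ from $(x_0,k_0)$.

**Step (2).** *A contraction at non-resonant pairs.*

Fix $|E|\le L^2$, and let $\Psi$ be given by (IV.6) with $z=E+i\varepsilon$. Fix $x_0\in\Lambda$ with $|x_0|>2M$, and set
$$Q_k=\mathbf 1(k\le E-H_2<k+\sigma),\qquad m(x,k)=\|n_xQ_k\Psi\|,\qquad\bar m=\max_{|y-x_0|\le2M}\|n_y\Psi\| .$$
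Split $W_2=W^<+W^>$ according to whether $\omega\le\sigma$ or $\omega>\sigma$. The term $W^<$ connects $Q_k$ only to $Q_k$ and $Q_{k\pm\sigma}$.

Let $Q=\mathbf 1(H_2\le2L^2)$. The usual bounds on field operators, together with $\|\omega^{-1/2}ve^{-\beta\omega}\|^2\le C/\beta$, give
$$\|W_2Q\|,\ \|W^<Q\|\le CL\beta^{-1/2}\le\sigma,\qquad\|W^>Q\|\le CLe^{-\beta\sigma}\le\varepsilon^3 .\tag{IV.7}$$

Let $(x,k)$ be non-resonant, with $|x-x_0|\le M$ and $-E_--1\le k\le L^2$. Put $B=B_\ell(x)$, and note that $0\notin B$. Applying $\mathbf 1_BQ_k$ to $(\widehat K-z)\Psi=\psi_0$, we obtain
$$(\widehat H_B^\beta-k)\mathbf 1_BQ_k\Psi=\mathbf 1_B\Delta\mathbf 1_{\Lambda\setminus B}Q_k\Psi+(z-H_2-k)\mathbf 1_BQ_k\Psi-Q_kW_2\mathbf 1_B\Psi .$$
We invert $\widehat H_B^\beta-k$. For the first term we use $\Theta_\ell\le e^{-L^2}$, and for the others Lemma IV.2(a) and (IV.7). Since $C\ell^d(e^{-L^2}+\sigma/\eta)\le e^{-1}$, we find
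$$m(x,k)\le e^{-1}\max m(x',k')+\varepsilon^{5/2}\,\bar m .\tag{IV.8}$$
The maximum is over pairs within distance $\ell+1$ of $(x,k)$. For $k>L^2$ the inequality is trivial, because $Q_k=0$.

**Step (3).** *We prove that $\|n_{x_0}\Psi\|\le\bar m/2$.*

Let $-E_-\le k_0\le L^2$, and take $s$ from $(*)$. Let $\Pi$ be the sum of the projections $n_xQ_k$ over all pairs within distance $s$ of $(x_0,k_0)$. The compression $\Pi\widehat K\Pi$ is again an operator of the form $\widehat K$, with $A$ replaced by its compression. By (IV.1) and (IV.7),
$$\|\Pi\Psi\|\le\frac2\varepsilon\big\|\Pi\widehat K(\mathbf 1-\Pi)\Psi\big\|\le\frac{M^C}\varepsilon\big(\max m(x,k)+\varepsilon^3\bar m\big),$$
where the maximum is over pairs at distance in $(s,s+1]$ from $(x_0,k_0)$.

Starting from such a pair, $(*)$ allows us to iterate (IV.8) $2L$ times. All energies met are at least $-E_--1$, since $M\eta<1$. The iteration gives $m(x,k)\le2\varepsilon^2\bar m$, and hence $m(x_0,k_0)\le M^C\varepsilon\,\bar m$.

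Let $Q_-=\mathbf 1(E-H_2<-E_-)$. Summing over the polynomially many values of $k_0$, we get
$$\|n_{x_0}(\mathbf 1-Q_-)\Psi\|\le\bar m/4 .$$

It remains to estimate $\phi=n_{x_0}Q_-\Psi$. We have $\operatorname{Re}\widehat H^\beta_\Lambda\ge-1$ and $H_2+W_2\ge(1-L^{-2})H_2-1$. Therefore
$$\operatorname{Re}\langle\phi,(\widehat K-z)\phi\rangle\ge(E_-/2-3)\|\phi\|^2=(8d+4)\|\phi\|^2 .$$
By the equation for $\Psi$ and (IV.7), the left side is at most $(2d+1)\bar m\|\phi\|$. So $\|\phi\|\le\bar m/4$, which completes Step (3).

**Step (4).** *Removal of the weight.*

Let $\chi=\mathbf 1(|X|=D)$. We iterate Step (3) at least $D/(2M)-1$ times and use $\|\Psi\|\le2/\varepsilon$. This gives $\|\chi\Psi\|\le e^{-\beta L^3/4}$. By (IV.6),
$$\big\|\chi\,\mathbf 1(H_f\le L^2)(H_\Lambda-z)^{-1}\psi_0\big\|\le e^{\beta L^2-\beta L^3/4}\le e^{-L^2}\qquad(|E|\le L^2).$$

In Appendix A.2 we show that
$$\|H_\Lambda^n\psi_0\|\le(Cn)^n,\qquad\sup_t\|e^{cH_f}e^{-itH_\Lambda}\psi_0\|\le C .\tag{IV.9}$$
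For $n\le D$, the vectors $\chi H_\Lambda^j\psi_0$ with $j<n$ vanish. Hence
$$\|\chi(H_\Lambda-z)^{-1}\psi_0\|\le\varepsilon^{-1}(Cn/|E|)^n .$$
We use this for $|E|>L^2$, with $n=\lfloor cL^2\rfloor$. Plancherel's theorem and the second bound in (IV.9) now give
$$\int_0^\infty e^{-2\varepsilon t}\,\|\chi e^{-itH_\Lambda}\psi_0\|^2dt\le e^{-cL^2}.$$
By Duhamel's formula,
$$\|\psi_t-e^{-itH_\Lambda}\psi_0\|\le2d\int_0^t\|\chi e^{-isH_\Lambda}\psi_0\|\,ds ,$$
and the proposition follows. ∎

We can now prove ($\mathscr T1$). Bounded hopping implies $\|e^{|X|}\psi_t\|\le e^{Ct}$, and hence $\||X|^p\psi_t\|\le C_p(1+t)^p$. For $e^{L-1}\le t\le e^L$, Proposition IV.5 and the Cauchy–Schwarz inequality give
$$\langle\psi_t,|X|^p\psi_t\rangle\le L^{\kappa p}+C_p\,e^{pL}\big(e^{-cL^2}+\mathbf 1_{\mathcal G_L^c}\big).$$
The expectation of the last term is summable in $L$. This proves ($\mathscr T1$). ∎

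## V. Proof of Statement ($\mathscr T2$) in the main Theorem

We show that the particle cannot remain in a box whose ground state energy is higher than what is available nearby. The first lemma is the basic comparison.

**Lemma V.1.** *Let $B\subset\Lambda$ be boxes with $0\in\Lambda$, and let $\chi:\Lambda\to[0,1]$ be supported in $B$. Let $\tau\ge1$, $\operatorname{Im}z>0$ and $\psi=(H_\Lambda-z)^{-1}\psi_0$. Then*
$$\|e^{-\tau H_B}\chi\psi\|^2\le8\,e^{-2\tau\mathcal E(B)}\sum_{x\in\Lambda}\frac{\|e^{-\tau H_\Lambda}n_x\psi\|^2}{Z^\Lambda_{2\tau}(x,x)} .$$

*Proof.* Split the field as in Section IV.C, with $\beta=\tau$. By (IV.3) and (IV.1), the expectation of the number of hard bosons in $\Psi$ is at most $Cg^2\|\Psi\|^2$. Here we use $\nu>1$. Hence
$$\|\Psi\|^2\le\tfrac43\|P\Psi\|^2 .\tag{V.1}$$

Let $F=F_Y^\pm$ for a path $Y$ of duration $2\tau$. The function $f=F/\sqrt{1-e^{-2\tau\omega}}$ is admissible. We have
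$$\|F(\zeta\omega)\|_{\ell^2}\le C|g|\,|v(\zeta\omega)|\min(\tau,1/\omega),\qquad|1-e^{-2\tau\zeta\omega}|\ge c\min(1,\tau\omega).$$
Thus $\|f_\zeta\|\le C|g|$, uniformly in $\tau$ and $Y$.

The hard annihilation operators satisfy $a(f)\Gamma(J)=\Gamma(J)a(F)$. So (IV.2) gives
$$e^{-\tau H_f}e^{-a(F)}n_x\psi=Pe^{-a(f_\zeta)}n_x\Psi .$$
The right side differs from $Pn_x\Psi$ by at most $C|g|\|n_x\Psi\|$ in norm.

Now use (II.2) at time $2\tau$. Its integrand is the scalar product of two such vectors, and its measure is positive. For $x=y$ we obtain
$$\|e^{-\tau H_\Lambda}n_x\psi\|^2\ge Z^\Lambda_{2\tau}(x,x)\big(\|Pn_x\Psi\|^2-C|g|\|n_x\Psi\|^2\big).$$
By (V.1), the sum in the statement is therefore at least $\frac12\|P\Psi\|^2$. In the same way,
$$\|e^{-\tau H_B}\chi\psi\|^2\le(1+C|g|)^2\sum_{x,y\in B}Z^B_{2\tau}(x,y)\|n_x\Psi\|\|n_y\Psi\|\le4e^{-2\tau\mathcal E(B)}\|P\Psi\|^2 .$$
The two bounds together prove the lemma. ∎

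We also need to know that the ground state energy of a large cube fluctuates.

**Lemma V.2.** *Let $0<\alpha<1/10$. For large $R$, every interval $I$ of length $R^{-5\alpha}$ satisfies $\mathbb P(\mathcal E(\Lambda_R)\in I)\le R^{-\alpha}$.*

The proof is in Appendix A.3.

**Step (1).** *Choice of the scales and of the event.*

Fix $\alpha<\min(\delta,1)/10$. Let $L=\lceil\log T\rceil$, and let $\Lambda=\Lambda_D$ be as in Proposition IV.5. In this section we put
$$\varepsilon=1/T,\quad R=\lfloor L^{1-9\alpha}\rfloor,\quad\gamma=\tfrac14R^{-5\alpha},\quad\ell=\lceil R^{1+2\alpha}\rceil,\quad\tau=R^{1+8\alpha}.$$
As $T\to\infty$, we have $\tau=o(L)$, $\ell=o(\tau\gamma)$ and $R\gamma\to\infty$.

Let $E_0$ be the smallest number with $\mathbb P(\mathcal E(\Lambda_R)\le E_0)\ge R^{-\alpha}$. With probability tending to one, the event $\mathcal G_L$ occurs and:

- $\mathcal E(\Lambda_R)>E_0+4\gamma$. This follows from Lemma V.2.
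- Every $B_\ell(x)$, $x\in\Lambda$, contains a cube $B'$ of radius $R$ with $\mathcal E(B')\le E_0$. Indeed, it contains $cR^{2\alpha d}$ disjoint cubes of that radius. So the condition fails with probability at most $|\Lambda|e^{-cR^\alpha}$.

We work on this event. By (II.5),
$$Z^\Lambda_{2\tau}(x,x)\ge e^{-2\tau(E_0+\gamma)}\qquad(x\in\Lambda).\tag{V.2}$$

**Step (2).** *The resolvent is small near the origin.*

Fix $E'\ge1$. Let $|E|\le E'$ and $\psi=(H_\Lambda-E-i\varepsilon)^{-1}\psi_0$. We split the spectrum of $H_\Lambda$ at $E-\gamma$ and use Lemma IV.3. For large $T$,
$$\sum_x\|e^{-\tau(H_\Lambda-E)}n_x\psi\|^2\le\Big(e^{2\tau\gamma}+\frac{C_{E'}\,\varepsilon\,e^{2\tau(E'+1)}}{g^2\gamma^{\nu+2}}\Big)\|\psi\|^2\le2e^{2\tau\gamma}\|\psi\|^2 .$$

Let $B=\Lambda_R$ and $\chi(x)=\min\{1,\,2(1-|x|/R)_+\}$. Lemma V.1 and (V.2) yield
$$\|e^{-\tau(H_B-E)}\chi\psi\|\le4e^{-2\tau\gamma}\|\psi\| .$$
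Since $\|[h,\chi]\|\le C/R$, we also have
$$\|(H_B-E)\chi\psi\|\le(C/R+\varepsilon)\|\psi\|+1 .$$
Splitting the spectrum of $H_B$ at $E+\gamma$, we conclude that
$$\|\chi\psi\|\le e^{\tau\gamma}\|e^{-\tau(H_B-E)}\chi\psi\|+\gamma^{-1}\|(H_B-E)\chi\psi\|\le o(1)\|\psi\|+\gamma^{-1}.\tag{V.3}$$
The term $o(1)$ is uniform in $E$ and in the potential.

**Step (3).** *Integration over the energy.*

The measure $(\varepsilon/\pi)\|\psi\|^2dE$ is the spectral measure of $\psi_0$, convolved with a Poisson kernel. It has mass one. Since $\|H_\Lambda\psi_0\|\le C$, it gives mass at most $C/E'$ to $\{|E|>E'\}$. By Plancherel's theorem and (V.3),
$$2\varepsilon\int_0^\infty e^{-2\varepsilon t}\|\chi e^{-itH_\Lambda}\psi_0\|^2dt=\frac\varepsilon\pi\int\|\chi\psi\|^2dE\le o(1)+\frac C{E'} .$$
For $t\le T$, Proposition IV.5 allows us to replace $e^{-itH_\Lambda}\psi_0$ by $\psi_t$. Moreover, $\chi=1$ for $|x|\le(\log T)^{1-\delta}$ when $T$ is large. Letting first $T\to\infty$ and then $E'\to\infty$ proves ($\mathscr T2$). ∎

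## VI. Proof of Statement ($\mathscr T3$) in the main Theorem

Let $P_E=\mathbf 1(H=E)$. Then $P_E\psi_0$ is the limit of $T^{-1}\int_0^Te^{iEt}\psi_t\,dt$. By ($\mathscr T2$) and Fatou's lemma, almost surely $n_xP_E\psi_0=0$ for all $x$ and all $E$. The law of $V$ is translation invariant. Hence, almost surely, $P_EP=0$ for all $E$.

Fix such a potential and $E\in\mathbb R$. We apply Lemma IV.1 with $A=h$ and $\beta=\infty$. The semigroup $e^{-it\widehat K}$ is bounded. By the mean ergodic theorem, $-i\eta(\widehat K-E-i\eta)^{-1}$ converges strongly to a projection $\Pi$ as $\eta\downarrow0$.

On the other hand, $\eta\,G(E+i\eta-\zeta H_f)\to0$ strongly. On the range of $P$ this follows from $P_EP=0$. On the orthogonal complement it follows from
$$\|\eta\,G(E+i\eta-\zeta s)\|\le\frac{\eta}{\eta+s/\sqrt2}$$
and dominated convergence. Therefore (IV.1) gives $\|\Pi\|\le C|g|<1$, so that $\Pi=0$.

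By (IV.2), $Pe^{a(f)}P_Ee^{a^*(f')}P=0$ for all admissible $f,f'$. The corresponding exponential vectors are total in $\mathcal F$. Hence $P_E=0$. ∎

This completes the proof of Theorem III.1, apart from the three deferred arguments.

## Appendix A

### 1. Proof of Lemma IV.1

The operator $-i\widehat K$ is a perturbation, with relative bound zero, of a normal operator. Its numerical range lies in a left half-plane, so it generates a semigroup.

Put $u=(v_\beta)_\zeta$ and $q_t=e^{-it\zeta\omega}$. We expand $e^{-it\widehat K}$ in its Dyson series in $g$ and apply Wick's theorem. A contraction between two vertices at sites $x,y$ and times $s>s'$ equals
$$\delta_{xy}\int q_{s-s'}u^2\,d\omega=\delta_{xy}\int e^{-i(s-s')\omega}v_\beta^2\,d\omega ,$$
by Cauchy's theorem. It is the same as for $K$. Summing over the contracted vertices first, we therefore get
$$e^{-it\widehat K}=\sum_{n\ge0}(-ig)^n\sum_{I\subset\{1,\dots,n\}}\ \int\limits_{0<t_1<\dots<t_n<t}\ \sum_{x_1,\dots,x_n}\mathcal M\otimes\prod_{i\in I}a^*_{x_i}(q_{t-t_i}u)\ \Gamma(q_t)\prod_{i\notin I}a_{x_i}(q_{t_i}u),\tag{A.1}$$
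where
$$\mathcal M=Pe^{-i(t-t_n)K}n_{x_n}\cdots e^{-i(t_2-t_1)K}n_{x_1}e^{-it_1K}P$$
contains only the *undilated* dynamics.

Regard $\mathcal M$ as an operator matrix with rows $(x_i)_{i\in I}$ and columns $(x_i)_{i\notin I}$. It has norm at most one. Indeed, it is a product of contractions, of isometries $\phi\mapsto(n_x\phi)_x$, and of their adjoints.

The same observation bounds the sums over sites in each individual pairing. Between exponential vectors, the terms with $n$ free vertices and $k$ contractions are thus bounded in total by $(Ct)^{n+2k}/(n!\,k!)$, where $C$ depends on the vectors. This justifies the rearrangement.

Formula (A.1) also holds for $K$, with $\zeta=1$. Between admissible exponential vectors, all the frequency integrals in the two formulas agree by Cauchy's theorem. Once the semigroup is known to be bounded, a Laplace transform gives (IV.2).

To estimate (A.1), let $0\le p(\omega)\le1$. For every $\phi\in\mathcal F$,
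$$\sum_{x_1,\dots,x_k}\int\prod_{i=1}^k(1-p(\omega_i))\,\big\|\Gamma(p^{1/2})a_{x_1}(\omega_1)\cdots a_{x_k}(\omega_k)\phi\big\|^2d^k\omega\le k!\,\|\phi\|^2 .\tag{A.2}$$
Indeed, on the $N$-boson sector the left side is $k!$ times the expectation of the terms with exactly $k$ factors $1-p$ in $\prod_{j=1}^N\big(p(\omega_j)+(1-p(\omega_j))\big)=1$.

Take $p=|q_t|=e^{-t\omega/\sqrt2}$ and $b(s)=\|q_su\,(1-p)^{-1/2}\|$. Consider a term of (A.1) with $m$ creation and $k$ annihilation operators, summed over the sites. By (A.2) and the Cauchy–Schwarz inequality, its norm is at most
$$\sqrt{m!\,k!}\ \prod_{i\in I}b(t-t_i)\prod_{i\notin I}b(t_i).$$
Since $(1-p)^{-1}\le1+\sqrt2/(t\omega)$, we have
$$b(s)^2\le C(1+s)^{-\nu-1}+Ct^{-1}(1+s)^{-\nu}.$$
As $\nu>1$, it follows that $\int_0^tb(s)\,ds\le C$, uniformly in $t$.

Summing over $I$ and integrating over the ordered times produces a factor $1/(m!\,k!)$. Thus
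$$\big\|e^{-it\widehat K}-(Pe^{-itK}P)\otimes\Gamma(q_t)\big\|\le\sum_{m+k\ge1}\frac{(C|g|)^{m+k}}{\sqrt{m!\,k!}}\le C|g| .$$
This bounds the semigroup by $2$, and a Laplace transform gives (IV.1). ∎

### 2. Proof of (IV.9)

Expand $H_\Lambda^n\psi_0$ into words in $h$, $H_f$ and the two parts of the interaction. We use the norms $\|e^{bH_f}\cdot\|$ with $0\le b\le b_0=1/(2\omega_c)$. Each letter $H_f$ costs a factor $n/b_0$, if $b$ is lowered by $b_0/n$. Each other letter costs at most $C\sqrt n$, since there are at most $n$ bosons. This proves the first bound.

It follows that $\|e^{2bH_\Lambda}\psi_0\|\le C$ for a small constant $b>0$. It remains to show that $\|e^{bH_f}e^{-2bH_\Lambda}\|\le C$.

In (II.2) with $\tau=2b$, multiplication by $e^{bH_f}$ turns the integrand into
$$e^{-a^*(e^{b\omega}F_Y^+)}\,e^{-bH_f}\,e^{-a(F_Y^-)} .$$
By (A.2) with $p=e^{-b\omega}$, this operator is bounded uniformly in $Y$. The matrix $Z^\Lambda_{2b}(x,y)$ has nonnegative entries and norm at most $e^{2b}$. This gives the required bound. ∎

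### 3. Proof of Lemma V.2

Let $\Lambda=\Lambda_R$, $\beta=\infty$ and $\mathcal E=\mathcal E(\Lambda)$. Let $\varphi$ and $w$ be as in (F2), and put $p_x=\|n_x\varphi\|^2\ge w_x^2$.

**Step (1).** *With probability at least $1-1/R$, some site has $w_x^2\ge(\log R)^{-C}$.*

Put $\ell=\lceil(\log R)^{24}\rceil$, $\eta=R^{-4d}$ and $\sigma=\eta^2$. By Proposition IV.4 and Lemma IV.2, the following two conditions hold with probability at least $1-1/R$.

- $\Theta_\ell(x,k)\le e^{-(\log R)^2}$ for all $x\in\Lambda$ and $k\in\sigma\mathbb Z\cap[-1,E_+]$.
- There is no $k\in\eta\mathbb Z$ at which two disjoint boxes $B_\ell(x)$ both have $r_{B_\ell(x)}(k,\eta)>1/24$.

Indeed, the second condition fails with probability at most $CR^{2d}\eta^{-1}(\ell^d\eta)^2$.

Choose $k\in\sigma\mathbb Z\cap[-1,E_+]$ with $|k-\mathcal E|\le\sigma$. By Lemma IV.2(c), the set $S$ of sites with $r_{B_\ell(x)}(k,\eta)>1/12$ has diameter at most $2\ell$. Put
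$$\Psi=-i\varepsilon\,(\widehat H_\Lambda^\infty-\mathcal E-i\varepsilon)^{-1}(w\otimes\Omega).$$
By Lemma IV.1, $\|\Psi\|\le2$ and $\|(\widehat H_\Lambda^\infty-k)\Psi\|\le2\sigma+3\varepsilon$. Moreover, $P\Psi\to\|w\|^2\,w\otimes\Omega$ as $\varepsilon\downarrow0$.

For $x\notin S$, the geometric resolvent identity gives
$$\|n_x\Psi\|\le C\ell^de^{-(\log R)^2}+(2\sigma+3\varepsilon)/\eta .$$
Hence $w_x\le C\eta$ outside $S$. It follows that $\sum_{x\in S}w_x^2\ge1/4$, which proves the claim.

**Step (2).** *With probability at least $1-2/R$, some site has $p_x\ge R^{-\alpha}$ and $V_x\ge R^{-\alpha}$.*

Let $b$ be a large constant, depending on $\alpha$. The probability that $V<R^{-\alpha}$ throughout some $B_b(x)$ is at most $CR^d(CR^{-\alpha})^b\le1/R$. By (II.4), $w$ changes by at most a constant factor over the distance $b$. The claim follows from Step (1).

**Step (3).** *Averaging over one site.*

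Fix $x$, and condition on the potential at all other sites. By the variational principle, $\mathcal E$ is a concave function of $V_x$, and $p_x$ is a supergradient. Thus $\{V_x:p_x\ge R^{-\alpha}\}$ is an initial subinterval of $[0,\lambda]$. On it, $\mathcal E$ increases with slope at least $R^{-\alpha}$.

If this subinterval reaches $R^{-\alpha}$, its conditional probability is at least $cR^{-\alpha}$. The part of it where $\mathcal E\in I$ has conditional probability at most $C|I|R^\alpha$. Therefore
$$\mathbb P\big(\mathcal E\in I,\ p_x\ge R^{-\alpha},\ V_x\ge R^{-\alpha}\big)\le C|I|R^{2\alpha}\,\mathbb P(p_x\ge R^{-\alpha}).$$
Since $\sum_xp_x=1$, at most $R^\alpha$ sites have $p_x\ge R^{-\alpha}$. Summing over $x$ and using Step (2), we get
$$\mathbb P(\mathcal E\in I)\le2/R+C|I|R^{3\alpha}\le R^{-\alpha}$$
for large $R$. ∎
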